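# Sampling weighted tableaux with prescribed content

Claude

*Autonomous unpublished manuscript*

## Abstract

Fixing the content of a semistandard tableau turns its enumeration into a difficult coefficient extraction problem. We consider this problem when each cell also has its own interval of permitted entries and its own weights, subject to a monotone likelihood ratio condition. This family contains flagged Kostka numbers, completions of partly filled tableaux, and permanents. We prove that its normalised generating polynomials are Lorentzian, and give a fully polynomial randomised approximation scheme for every coefficient, together with an approximate sampler. Both results rest on an elementary identity between quadratic forms. Without the monotonicity condition, or with lists in place of intervals, approximation is NP-hard.

## 1 Introduction

The Kostka number counts semistandard tableaux of a given shape and content. Many related counts place further conditions on individual cells. Bounds on each row give flagged Schur polynomials, and hence vexillary Schubert polynomials [10]. Bounds on each cell give Gelfand–Tsetlin patterns lying between an arbitrary floor and ceiling.

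Prescribing the content makes these objects difficult to count or sample. Exact computation of Kostka numbers is #P-hard [8], and the associated polytopes can have non-integral vertices [4]. Huh, Matherne, Mészáros and St. Dizier [5] used algebraic geometry to show that normalised Schur polynomials are Lorentzian, and conjectured the same for skew shapes. Leake and Zhang [7] have recently estimated Kostka numbers by convex optimisation.

A successful way to handle such constraints is to let a Markov chain violate them slightly, and to learn weights for the violations during annealing. This was introduced for the permanent by Jerrum, Sinclair and Vigoda [6], and has now been extended to common bases of two matroids [9, 3]. However, tableaux also obey order constraints between cells, which are not matroid constraints.

In this paper we treat every skew shape, arbitrary bounds on each cell, and all cell weights with monotone likelihood ratios. We prove the Lorentzian property (Theorem 1) and give an approximation scheme (Theorem 3). We know of no earlier proof of either statement for general bounds or weights.

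From [9] we take two ideas: passing a balanced signed measure down a decision tree under the control of a quadratic potential, and proving convergence only for densities that are constant on each class of violations. The matrices in our field step, and their monotone weights, resemble those of Chan and Pak [2] for poset antimatroids. There are two new ingredients. One is an identity that preserves the Lorentzian signature as a horizontal strip is built. The other is a very weak, strictly decreasing field, which controls the additional flow caused by repeated entries in a row. All proofs are in the supplement.

## 2 Weighted tableaux

Let $\lambda/\mu$ be a skew shape with $n\ge1$ cells, where $\lambda$ has $k$ rows and $N=|\lambda|$. Shapes are given in unary. A semistandard tableau $T$ fills the cells with letters from $\{1,\dots,m\}$, weakly increasing along rows and strictly increasing down columns. Its content records how often each letter occurs.

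Each cell $z$ has bounds $1\le \ell_z\le u_z\le m$ and weights $w(z,h)>0$. We call $T$ *admissible* if $\ell_z\le T(z)\le u_z$ for every $z$. The bounds are arbitrary. For the weights we assume that, for each $h<m$,
$$\frac{w(z,h+1)}{w(z,h)}\quad\text{does not decrease when $z$ moves right or down within }\lambda/\mu. \tag{M}$$
The quantity of interest is
$$K(c)=\sum_{T\text{ admissible of content }c}\ \prod_z w(z,T(z)).$$

We use the following facts from [1]. A homogeneous polynomial of degree $n\ge 2$ with all coefficients positive is Lorentzian if every partial derivative of order $n-2$ has a Hessian with at most one positive eigenvalue. Linear forms with nonnegative coefficients are Lorentzian. Limits of Lorentzian polynomials are Lorentzian, and Lorentzian polynomials have M-convex support.

We write $e_1,\dots,e_k$ for the unit vectors indexed by rows, and $y_1,\dots,y_m$ for those indexed by letters. All partitions have at most $k$ rows. Row $a$ is *open* at a partition $\kappa$ if $\kappa+e_a$ is a partition. A *strip* is a horizontal strip: $\nu/\kappa$ is a strip if $\kappa_a\le\nu_a\le\kappa_{a-1}$ for all $a$, with $\kappa_0=\infty$.

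## 3 Annealing with one misplaced letter

### 3.1 Relaxed tableaux

We first replace the bounds and the outer shape by penalties. A *relaxed tableau* is a chain $\mu=\kappa^0\subseteq\dots\subseteq\kappa^m$ in which each $\kappa^h/\kappa^{h-1}$ is a strip, whose cells carry the letter $h$.

For $0\le\eta<1$, a positive function $\omega$ on boxes is an *$\eta$-field* if
$$\omega(i+1,j)\le\omega(i,j),\qquad \omega(i,j+1)\le(1-\eta)\,\omega(i,j).$$
Put $\omega(\kappa)=\prod_{z\in\kappa}\omega(z)$ and $\psi(\kappa)=\prod_{(i,j)\in\kappa}2^{-i-j}$. Given $\eta$-fields $\omega_1,\dots,\omega_m$, define
$$\mathrm{wt}(T)=\psi(\kappa^m)\prod_{h=1}^m\omega_h(\kappa^h),$$
and let $Z(\gamma)$ be the total weight of relaxed tableaux of content $\gamma$. This is positive for every $\gamma\ge0$, since all letters may go in the first row.

Let $A^h$ be the smallest partition containing $\mu$ and all cells with $u_z\le h$. Let $B^h$ be the largest partition inside $\lambda$ containing no cell with $\ell_z>h$. Then $T$ is admissible of shape $\lambda/\mu$ exactly when
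$$V(T):=\sum_h\big(|A^h\setminus\kappa^h|+|\kappa^h\setminus B^h|\big)=0 .$$
Put $\chi_h(z)=\mathbf 1(z\notin B^h)-\mathbf 1(z\in A^h)$ and $\rho_h(z)=w(z,h+1)/w(z,h)$, with $\rho_m=1$. Extend $\rho_h$ by its minimum on $\mu$ and by its maximum outside $\lambda$. Both $\chi_h$ and $\rho_h$ are nondecreasing to the right and downwards. Hence for $0<\zeta\le1$,
$$\omega_h=\zeta^{\chi_h}/\rho_h \tag{1}$$
is a $0$-field. Up to a constant, $\zeta$ contributes the factor $\zeta^{V(T)}$, and an admissible $T$ has weight proportional to $\prod_z w(z,T(z))$. Letting $\zeta\to0$ leads to our first result.

**Theorem 1.** *Under (M), the polynomial $\sum_c K(c)\prod_h X_h^{c_h}/c_h!$ is Lorentzian or zero. In particular, the attainable contents form an M-convex set, and*
$$K(c)^2\ge K(c+y_i-y_j)\,K(c-y_i+y_j).$$

### 3.2 The slide chain

Fix a content $c$ of size $n$. We delete unused letters, which preserves (M). If a cell is left with no permitted letter then $K(c)=0$. Thus we may assume that every $c_h\ge1$, so $k,m,n\le N$.

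Let $\Omega_0$ be the set of relaxed tableaux of content $c$. For $i\ne j$ let $\Omega_{ij}$ be those of content $c-y_i+y_j$. Given positive scales $\theta_1,\dots,\theta_m$, put $\varpi=\mathrm{wt}$ on $\Omega_0$ and $\varpi=(\theta_j/\theta_i)\,\mathrm{wt}$ on $\Omega_{ij}$. Let $\pi$ be the probability distribution proportional to $\varpi$. The scales are *$A$-balanced* if
$$g_{ij}:=\frac{\theta_j\,Z(c-y_i+y_j)}{\theta_i\,Z(c)}\le A\quad\text{for all }i,j.$$

The moves are a version of Schützenberger's jeu de taquin slides. Suppose that $\nu/\kappa$ is a strip and $b$ is open at $\nu$. Call $(\nu,b)$ an *entry pair* if $(\nu+e_b)/\kappa$ is also a strip. The *predecessor* of $b$ is $b$ for an entry pair, and $b-1$ otherwise.

Now let $S=(\kappa^l)$ be a relaxed tableau of content $c-y_o$ for some letter $o$, and let $b$ be open at $\kappa^m$. Starting from $b_m=b$, take successive predecessors $b_{m-1},b_{m-2},\dots$. Whenever $(\kappa^j,b_j)$ is an entry pair, define $T(S,b,j)$ by replacing $\kappa^l$ with $\kappa^l+e_{b_l}$ for all $l\ge j$. It has content $c-y_o+y_j$.

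Let $\mathcal C(S)$ be the set of these tableaux. Two tableaux are *neighbours* if they belong to a common $\mathcal C(S)$. Lemma 2 shows that each tableau has at most $k^2m^2$ neighbours, which can be listed in polynomial time.

> **Algorithm 1: one step of the slide chain**
> 1. From $T$, propose each neighbour $T'$ with probability $1/(2k^2m^2)$. With the remaining probability, stay at $T$.
> 2. Accept $T'$ with probability $\min\{1,\varpi(T')/\varpi(T)\}$.

**Theorem 2.** *Suppose that $\eta>0$ and the scales are $16$-balanced. Start Algorithm 1 from a measure whose density $g$ with respect to $\pi$ lies in $[0,M]$ and is constant on each $\Omega_{ij}$. After $\tau$ steps, its $\ell^1$ distance from $\pi(g)\,\pi$ is at most $M\sqrt{\Gamma/\tau}$, where $\Gamma=O(N^{14}/\eta)$.*

The density may be arbitrary on $\Omega_0$. A sample of content $c$ for slightly different fields is therefore a valid start.

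### 3.3 Annealing estimator

We begin with fields that concentrate on the tableau $T_0\in\Omega_0$ with all its letters in the first row. We then move in small steps to fields close to (1). Section D specifies this path.

> **Algorithm 2: estimating $K(c)$**
> 1. Set all scales to $1$, and estimate the initial $Z(c)$ by $\mathrm{wt}(T_0)$.
> 2. At each stage, draw independent samples by running Algorithm 1 through all stages so far, with their stored scales.
> 3. Estimate the ratio between the next value of $Z(c)$ and the current one by importance sampling.
> 4. Calibrate the scales for the next stage.
> 5. At the last stage, multiply the estimates and divide by the known constant of proportionality.

**Theorem 3.** *Suppose the weights are rational and satisfy (M), and let $\varepsilon,\delta\in(0,1)$. There is a randomised algorithm that, with probability at least $1-\delta$, returns a number between $(1-\varepsilon)K(c)$ and $(1+\varepsilon)K(c)$. Its running time is polynomial in the input length, $1/\varepsilon$ and $\log(1/\delta)$. If $K(c)>0$, one can also sample within total variation distance $\varepsilon$ of the weighted distribution on admissible tableaux of content $c$, in time polynomial in the input length and $1/\varepsilon$.*

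### 3.4 Calibration of $\theta$

The ratios $Z(c-y_i+y_j)/Z(c)$ can be exponentially large, so the scales must be learnt. Since $g_{ij}=\pi(\Omega_{ij})/\pi(\Omega_0)$, samples give estimates $\hat g_{ij}\ge 0$ with additive error at most $1/32$. Let $G_{ij}$ be the least power of two that is at least $\hat g_{ij}+1/32$. We find integers $p_i$ such that
$$2^{p_j-p_i}G_{ij}\le8\qquad(i\ne j), \tag{2}$$
and multiply $\theta_i$ by $2^{p_i}$. This is a shortest path computation, and we show in Section D that it has a solution.

## 4 Examples

### 4.1 Flags and partly filled tableaux

Unit weights satisfy (M). Bounds that depend only on the row give every coefficient of a flagged skew Schur polynomial. Taking $\ell_z=u_z$ on any set of cells counts the completions, with given content, of a partly filled tableau.

For a cell $(i,j)$, the inequality $\kappa^h_i\ge j$ is equivalent to $T(i,j)\le h$. So the results also cover skew Gelfand–Tsetlin patterns with prescribed row sums and arbitrary bounds on each entry.

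### 4.2 Permanents and tables

Suppose no two rows of the shape share a column, and give letter $h$ weight $R_{ih}>0$ throughout row $i$. Then (M) holds for every matrix $R$, and $K(c)$ is the sum of $\prod R_{ih}^{d_{ih}}$ over nonnegative integer tables $d$ with given margins. Unit margins give the permanent, so Theorem 3 extends the result of [6].

### 4.3 Lists in place of intervals

Consider an exact cover instance on $\{3,\dots,3p+2\}$ with at least $p$ triples. For each triple $e<f<g$, take a row of four cells with lists $\{1,2\},\{1,e\},\{1,f\},\{1,g\}$, with no two rows sharing a column. Ask for $p$ copies of $2$, one copy of each element, and $1$ in all other cells.

A row starting with $2$ must contain its whole triple. Hence a tableau exists exactly when there is an exact cover, and deciding this is NP-complete. Lists can be enforced by exponentially small weights, so (M) cannot be dropped from Theorem 3 unless NP = RP.

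## 5 Discussion

The proofs use only linear algebra and the recursion that builds a strip one cell at a time. No variety has to be associated with the bounds or weights, which is why they can be so general. We have not tried to optimise the large exponents. The results do not cover shapes given in binary. Nor do they cover Littlewood–Richardson coefficients, where the lattice condition couples consecutive strips.

## References

[1] P. Brändén and J. Huh. Lorentzian polynomials. *Ann. of Math.* 192, 2020.

[2] S. H. Chan and I. Pak. Log-concave poset inequalities. *J. Assoc. Math. Res.* 2, 2024.

[3] X. Chen and K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.

[4] J. A. De Loera and T. B. McAllister. Vertices of Gelfand–Tsetlin polytopes. *Discrete Comput. Geom.* 32, 2004.

[5] J. Huh, J. P. Matherne, K. Mészáros and A. St. Dizier. Logarithmic concavity of Schur and related polynomials. *Trans. Amer. Math. Soc.* 375, 2022.

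[6] M. Jerrum, A. Sinclair and E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM* 51, 2004.

[7] J. Leake and Z. Zhang. Bounding and approximating Kostka numbers. arXiv:2611.14322, 2026.

[8] H. Narayanan. On the complexity of computing Kostka numbers and Littlewood–Richardson coefficients. *J. Algebraic Combin.* 24, 2006.

[9] OpenAI. Approximate counting of common bases of two matroids. Preprint, github.com/openai/math, 2026.

[10] M. L. Wachs. Flagged Schur functions, Schubert polynomials, and symmetrizing operators. *J. Combin. Theory Ser. A* 40, 1985.

---

# Supplementary material

## A Proof of Theorem 1

### A.1 Partial partition functions

Write $v=(\kappa,\gamma)$ with $\gamma\in\mathbb Z^m$, and put $\kappa^*=\kappa+(k-1,\dots,1,0)$. A function given on partitions $\kappa$ is extended to all integer $\kappa$ with $\kappa^*\ge0$ by making it alternating in the entries of $\kappa^*$. Starting from $\Psi_m=\psi$, define $\Phi_h=\omega_h\Psi_h$ on partitions, extend it in this way, and put
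$$W_{h,i}(\kappa,\gamma)=\sum_{\substack{d_1,\dots,d_i\ge0\\ d_1+\dots+d_i=\gamma_h}}\Phi_h(\kappa+d,\gamma),\qquad \Psi_{h-1}=W_{h,k}.$$
The function $W_{h,i}$ is alternating in the first $i$ entries of $\kappa^*$. For $i\ge2$ it satisfies
$$W_{h,i}(v)=W_{h,i-1}(v)+W_{h,i}(v+e_i-y_h). \tag{3}$$
The last term vanishes if $\kappa_i=\kappa_{i-1}$. Iterating (3) shows that, when $\kappa_1\ge\dots\ge\kappa_i$, the sum defining $W_{h,i}$ can be restricted to $\kappa_a+d_a\le\kappa_{a-1}$ for $2\le a\le i$. At a partition it is therefore a sum over strips in the first $i$ rows. It is positive if $\gamma_j\ge0$ for all $j\ge h$, and zero otherwise. In particular, $Z(\gamma)=\Psi_0(\mu,\gamma)$.

The *directions* of $\Phi_h$ and $\Psi_h$ are $e_1,\dots,e_k,y_{h+1},\dots,y_m$. Those of $W_{h,i}$ also include $y_h$. For one of these functions $F$ and a real vector $x$ indexed by its directions, define
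$$L_F(v;x)=\sum_u x_uF(v+u),\qquad Q_F(v;x)=\sum_{u,u'}x_ux_{u'}F(v+u+u').$$
We abbreviate $x_{e_a}$ to $x_a$.

The *index* of a quadratic form is its number of positive eigenvalues. It cannot increase under a linear substitution or on passing to a smaller form. If $Q$ has index at most one, then
$$Q(u)>0\ \text{ and }\ Q(u,x)=0\quad\Longrightarrow\quad Q(x)\le0. \tag{4}$$

### A.2 Four steps

In each step $\kappa$ is a partition.

**Field step.** Let $F$ be $\Phi_h$ or $\Psi_h$, and put $\Delta_F(v;x)=\sum_{a\text{ open}}x_a^2F(v+2e_a)\ge0$. Suppose row $b$ is not open, and let $F_b=F(v+e_{b-1}+e_b)\ge0$. By alternation, the terms of $Q_F$ containing $x_b$ are
$$F_b(2x_{b-1}x_b-x_b^2)=F_b\,x_{b-1}^2-F_b\,(x_b-x_{b-1})^2 .$$
Moreover, $F_b=0$ unless row $b-1$ is open. After removing the negative squares we are left with a *reduced form* in the open rows and the letters. Its coefficient of $x_a^2$ is the sum of $F$ over the horizontal and vertical dominoes that can be added starting at the next box $z_a$ of row $a$.

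Define $x'$ by $x'_a=\omega_h(z_a)x_a$ on open rows, $x'_b=x'_{b-1}$ on other rows, and $x'=x$ on letters. The second box of a domino has field at most $\omega_h(z_a)$, and at most $(1-\eta)\omega_h(z_a)$ if the domino is horizontal. Comparing reduced forms gives
$$\begin{aligned}
L_{\Phi_h}(v;x)&=\omega_h(\kappa)L_{\Psi_h}(v;x'),\\
Q_{\Phi_h}(v;x)&\le\omega_h(\kappa)\big[Q_{\Psi_h}(v;x')-\eta\Delta_{\Psi_h}(v;x')\big],\\
\Delta_{\Phi_h}(v;x)&\le\omega_h(\kappa)\Delta_{\Psi_h}(v;x').
\end{aligned}\tag{5}$$

**Wall step.** Let $i\ge2$ and $\kappa_i=\kappa_{i-1}$. Let $\bar x$ be $x$ with $x_i$ replaced by $x_{i-1}$. By the same calculation, this replacement preserves $L_{W_{h,i}}$ and cannot decrease $Q_{W_{h,i}}$. At $v+e_i-y_h$, both forms change sign when $x_{i-1}$ and $x_i$ are exchanged, so they vanish at $\bar x$. By (3),
$$L_{W_{h,i}}(v;x)=L_{W_{h,i-1}}(v;\bar x),\qquad Q_{W_{h,i}}(v;x)\le Q_{W_{h,i-1}}(v;\bar x). \tag{6}$$

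**Split step.** Let row $i\ge2$ be open, and let $L,Q$ be the forms of $W_{h,i}$ at $v$. We either *place* a letter $h$ in row $i$ or *leave* that row. Let $L_1,Q_1$ be the forms of $W_{h,i}$ at $v+e_i-y_h$, and $L_2,Q_2$ those of $W_{h,i-1}$ at $v$. By (3),
$$L=L_1+L_2,\qquad Q=Q_1+Q_2,\qquad L_1(y_h-e_i)=L_2(e_i)=W_{h,i-1}(v+e_i),$$
and
$$Q_1(y_h-e_i,x)=Q_2(e_i,x)=L_{W_{h,i-1}}(v+e_i;x).$$
Hence, for every real $t$,
$$Q_1\big(x+t(y_h-e_i)\big)+Q_2(x-te_i)=Q(x)+t^2\,W_{h,i-1}(v+e_i+y_h). \tag{7}$$

**Top row step.** If $\gamma_h\ge0$, the forms of $W_{h,1}$ at $v$ equal those of $\Phi_h$ at $(\kappa+\gamma_he_1,\gamma)$, after adding the $y_h$ coordinate to $x_1$.

### A.3 The signature

**Lemma 1.** *For every partition $\kappa$ and every $\gamma\in\mathbb Z^m$, the forms $Q_{\Psi_h}$, $Q_{\Phi_h}$ and $Q_{W_{h,i}}$ at $(\kappa,\gamma)$ have index at most one.*

*Proof.* If $\gamma_j<0$ for a direction $y_j$, the form vanishes on the hyperplane $x_{y_j}=0$, which suffices. Assume otherwise.

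The reduced form of $\Psi_m$ is $\psi(\kappa)\big(\sum_{a\text{ open}}2^{-a-\kappa_a-1}x_a\big)^2$ minus a nonnegative diagonal form, since each of the at most two dominoes contributes half of the diagonal coefficient of this square. This gives the claim for $\Psi_m$. The field step passes it from $\Psi_h$ to $\Phi_h$, and the top row step passes it to $W_{h,1}$.

For $W_{h,i}$ use induction on $i$ and then on $\gamma_h$. At a wall, apply (6). Otherwise regard (7) as an identity between forms in $(x,t)$. The left side has index at most two. The coefficient of $t^2$ is positive, so the right side has index one more than $Q$. ∎

The Hessians required for $\sum_{|\gamma|=n}Z(\gamma)\prod_hX_h^{\gamma_h}/\gamma_h!$ are restrictions of $Q_{\Psi_0}$ to the letter directions. This polynomial is therefore Lorentzian. Take the fields (1), divide by the constant of proportionality, and let $\zeta\to0$. This proves Theorem 1. ∎

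## B Transport of signed measures

### B.1 Slides

**Lemma 2.** *Let $\nu/\kappa$ be a strip and let $b$ be open at $\nu$. Its predecessor is open at $\kappa$. For fixed $\kappa$, $r$ and open row $a$, the map $(\nu,b)\mapsto\nu+e_b$ is a bijection from the pairs with $|\nu/\kappa|=r$ and predecessor $a$ onto the strips of size $r$ over $\kappa+e_a$.*

*Proof.* For an entry pair, $\kappa_b\le\nu_b<\kappa_{b-1}$. For any other pair, $\nu_b=\kappa_{b-1}<\nu_{b-1}\le\kappa_{b-2}$. In both cases the predecessor $a$ is open and $(\nu+e_b)/(\kappa+e_a)$ is a strip. The inverse sends $\nu'$ to $(\nu'-e_a,a)$ if $a=k$ or $\nu'_{a+1}\le\kappa_a$, and to $(\nu'-e_{a+1},a+1)$ otherwise. ∎

So $T(S,b,j)$ is a relaxed tableau. Conversely, a tableau $T$, a letter $j$ and a row $b_j$ containing $j$ determine exactly one pair $(S,b)$. Each $T$ therefore lies in at most $km$ sets $\mathcal C(S)$, each of size at most $km$.

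### B.2 One letter

From now on $\eta>0$. Call $x$ *neutral* at $v$ if $L_F(v;x)=0$. For each letter direction define the potential
$$P_j=-Q_F(v-y_j;x).$$
If $\gamma\ge0$ and $x$ is neutral, then $P_j\ge0$, by Lemma 1 and (4) with $u=y_j$.

**Lemma 3.** *Let $W=W_{h,i}$, let $v=(\kappa,\gamma)$ with $\kappa$ a partition and $\gamma\ge0$, and let $x$ be neutral. Let $\nu$ range over the strips of size $\gamma_h$ over $\kappa$ in the first $i$ rows. There are vectors $x^\nu$, agreeing with $x$ in rows below $i$ and letters after $h$, with the following properties.*

*(a) Each $x^\nu$ is neutral for $\Phi_h$ at $(\nu,\gamma)$. For $j>h$, their potentials $P_j$ sum to at most that of $x$.*

*(b) If $b\le i$ is open at $\nu$ and $(\nu,b)$ is not an entry pair, then $x_b^\nu=x_{b-1}$. For entry pairs with $b\le i$ put $\beta(\nu,b)=x^\nu_b-x_b$. Every strip $\nu'/\kappa$ of size $\gamma_h+1$ in the first $i$ rows satisfies*
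$$\sum_{b:\ \nu'_b>\kappa_b}\beta(\nu'-e_b,b)=x_{y_h}.$$

*(c) With $\Delta=\sum_{b\le i\text{ open}}x_b^2\,W(v-y_h+2e_b)$,*
$$\sum_{(\nu,b)}\beta(\nu,b)^2\,\Phi_h(\nu+e_b,\gamma)\le6k\big(x_{y_h}^2W(v+y_h)+\Delta+P_h/\eta\big).$$

*Proof.* Apply wall and split steps from row $i$ upwards, and finish with the top row step. At a split, give the two children the vectors in (7). Since $L_2(e_i)>0$, we can choose $t$ to make the second child neutral, and then the first is neutral too.

A child with $\gamma_h=-1$ must have $y_h$ coordinate zero, by neutrality. All its potentials vanish, and we discard it. Applying (6) and (7) at $v-y_j$ shows that total potential never increases. This proves (a).

The first claim in (b) is the wall step. For the second, follow the branch that places the cells of $\nu'/\kappa$. A placement in row $b\ge2$ lowers $x_b$ by $t$ and raises $x_{y_h}$ by $t$. The branch to $\nu'-e_b$ departs at the last placement in row $b$, where it also lowers $x_b$ by $t$. So $\beta(\nu'-e_b,b)$ is minus the sum of the parameters used in row $b$.

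The final $y_h$ coordinate on our branch is therefore $x_{y_h}-\sum_{b\ge2}\beta(\nu'-e_b,b)$. If $\nu'_1>\kappa_1$, this is $\beta(\nu'-e_1,1)$. Otherwise the branch ends at a discarded child, and it is zero. This proves (b).

For (c), give each split the weight $\epsilon=L_2(e_i)$ of that step. By (7) it lowers the total $h$-potential by $t^2\epsilon$. Thus
$$\sum_{\text{splits}}t^2\epsilon+\sum_\nu P_h^\nu\le P_h, \tag{8}$$
where $P_h^\nu\ge0$ is the potential just before the top row step leading to $\nu$.

Suppose $\nu_1>\kappa_1$. Then $P_h^\nu=-Q_{\Phi_h}((\nu-e_1,\gamma);x^\nu)$, and neutrality says that $x^\nu$ is orthogonal to $e_1$ for this form. By (5), adding to the form $\eta$ times the terms of $\Delta_{\Phi_h}$ with $b\ge2$ leaves its index at most one. It also preserves this orthogonality. So (4) gives
$$P_h^\nu\ge\eta\sum_{b\ge2\text{ open at }\nu-e_1}(x_b^\nu)^2\,\Phi_h(\nu-e_1+2e_b,\gamma). \tag{9}$$

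Fix $b\ge2$ and the choices made below row $b$. Let $t_s$ and $\epsilon_s$ belong to the split reached after $s$ placements in row $b$, and put $a_s=t_0+\dots+t_s$. Here $\epsilon_s$ is the sum of $\Phi_h(\nu',\gamma)$ over the compatible strips $\nu'/\kappa$ of size $\gamma_h+1$ with $s+1$ cells in row $b$. The contribution to the left side of (c) is $\sum_s a_s^2\epsilon_s$. We have $a_0=t_0$ and, for $s\ge1$,
$$a_s^2\le3t_s^2+3x_b^2+3(x_b-a_{s-1})^2 .$$
We sum the three terms, with weights $\epsilon_s$, over all choices.

- The first terms are covered by (8).
- The second terms total at most $3\Delta$, since each such $\nu'$ is a strip of size $\gamma_h-1$ over $\kappa+2e_b$.
- For the third, $\nu=\nu'-2e_b+e_1$ has $\nu_1>\kappa_1$ and $x^\nu_b=x_b-a_{s-1}$. By (9) these terms total at most $3\sum_\nu P_h^\nu/\eta$.

Rows $b\ge2$ therefore contribute at most $3(\Delta+P_h/\eta)$. By (b) and Cauchy–Schwarz, row $1$ contributes at most $k$ times the sum of this quantity and $x_{y_h}^2W(v+y_h)$. ∎

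### B.3 All remaining letters

A *prefix* at $(h,i)$ specifies $\kappa^0,\dots,\kappa^{h-1}$ and the letters $h$ below row $i$. Let $\kappa$ be its shape and $p=\prod_{l<h}\omega_l(\kappa^l)$. Its completions with remaining content $\gamma\ge0$ have total weight $p\,W_{h,i}(v)$, where $v=(\kappa,\gamma)$. Suppose these completions have content $c-y_o$, and call their set $\mathcal S$.

A *mark* $u$ is one of the following, and comes with a letter $j(u)$ and a set of tableaux.

- The mark $y_j$, for $j\ge h$, has letter $j$. Its set consists of the completions with remaining content $\gamma+y_j$.
- The mark $e_{i+1}$, when row $i+1$ is open, has letter $h$. Its set consists of the completions after one more $h$ is put in row $i+1$.

The set has weight $d_u=p\,W_{h,i}(v+u)$. For a function $f$, let $f_u$ be its $\mathrm{wt}$-weighted mean on that set. Let $T_S$ maximise $\varpi$ on $\mathcal C(S)$, and put
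$$\mathcal D_S=\sum_{T\in\mathcal C(S)}\varpi(T)\big(f(T)-f(T_S)\big)^2 .$$

**Lemma 4.** *For distinct marks $u,u'$, put $F_j=p\,W_{h,i}(v-y_j+u+u')$. Then*
$$(f_u-f_{u'})^2\le\frac{6k\,\theta_o}{\eta}\left(\frac1{\theta_{j(u)}d_u}+\frac1{\theta_{j(u')}d_{u'}}+\sum_{j\ge h}\frac{2F_j}{\theta_j\,d_ud_{u'}}\right)\sum_{S\in\mathcal S}\mathcal D_S .$$

*Proof.* The vector $x=u/d_u-u'/d_{u'}$ is neutral. The diagonal terms $W_{h,i}(v-y_j+2u)$ are nonnegative. For $u=e_{i+1}$ this holds because they are sums of values of $\Phi_h$ at vectors obtained by adding one unit to a partition. Hence
$$p\,P_j\le2F_j/(d_ud_{u'}). \tag{10}$$

Apply Lemma 3 and the field step alternately, through letters $h,\dots,m$. In letter $h$, also set $\beta(\nu,b)=x_b$ for $b>i$. For $S=(\kappa^l)\in\mathcal S$, define a signed measure on $\mathcal C(S)$ by
$$\sigma_S(T)=\beta(\kappa^j,b_j)\,\mathrm{wt}(T)\qquad\text{for }T=T(S,b,j),\ j\ge h,$$
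and by zero for $j<h$. Here $\beta$ is evaluated along the branch $S$. By Lemmas 2 and 3(b),
$$\sum_S\sigma_S(f)=f_u-f_{u'} .$$

Each $\sigma_S$ has total mass zero. To see this, take $\beta=0$ for non-entry pairs. Then $x^{\kappa^h}_{b_h}=\beta(\kappa^h,b_h)$, and for $l>h$, Lemma 3(b) and the field step give
$$x^{\kappa^l}_{b_l}=\beta(\kappa^l,b_l)+\frac{\omega_{l-1}(\kappa^{l-1}+e_{b_{l-1}})}{\omega_{l-1}(\kappa^{l-1})}\,x^{\kappa^{l-1}}_{b_{l-1}} .$$
Unrolling this shows that
$$\sum_j\sigma_S\big(T(S,b,j)\big)=x_b^{\kappa^m}\,\Phi_m(\kappa^m+e_b)\prod_{l<m}\omega_l(\kappa^l).$$
The sum over $b$ vanishes by neutrality.

Let $E_j$ be the sum of $\sigma_S(T)^2/\mathrm{wt}(T)$ over all $S$ and $T=T(S,b,j)$. By Lemma 2, this is the left side of Lemma 3(c), multiplied by the prefix weight and summed over the prefixes at the start of letter $j$. If $j=h$ and the mark $e_{i+1}$ is used, there is one further term, $1/d_{e_{i+1}}$.

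For $j>h$, Lemma 3(a) and (5) show that the prefix-weighted sum of $P_j+\eta\Delta$ at the start of letter $j$ is at most the initial $pP_j$. For $j=h$ the same holds because $\Delta=0$. The coordinate $x_{y_j}$ does not change before letter $j$, so the first term in Lemma 3(c) sums to $x_{y_j}^2d_{y_j}$. Therefore
$$E_j\le6k\Big(\frac{\mathbf 1(j(u)=j)}{d_u}+\frac{\mathbf 1(j(u')=j)}{d_{u'}}+\frac{pP_j}{\eta}\Big).$$
Finally, $\sigma_S(f)=\sigma_S(f-f(T_S))$. Cauchy–Schwarz gives $(f_u-f_{u'})^2\le\big(\sum_j E_j\theta_o/\theta_j\big)\sum_S\mathcal D_S$, and (10) completes the proof. ∎

## C Proof of Theorem 2

Write $Z=Z(c)$, and let $\widetilde Z\ge Z$ be the total mass of $\varpi$. Let $f_0$ and $f_{ij}$ be the weighted means of $f$ on $\Omega_0$ and $\Omega_{ij}$. Let $\mathsf P$ be the transition kernel and $\mathcal E(f)=\langle f,(I-\mathsf P)f\rangle_\pi$. A pair of neighbours lies in at most $km$ sets $\mathcal C(S)$, so
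$$\mathcal D:=\sum_S\mathcal D_S\le2k^3m^3\,\widetilde Z\,\mathcal E(f). \tag{11}$$

**Means of the classes.** Apply Lemma 4 to the empty prefix, with $\gamma=c-y_i$ and marks $y_i,y_j$. Here $F_l=Z(c-y_l+y_j)$, and we obtain
$$g_{ij}Z\,(f_{ij}-f_0)^2\le\frac{6k}\eta\Big(g_{ij}+1+2\sum_l g_{lj}\Big)\mathcal D\le\frac{6k}{\eta}(17+32m)\,\mathcal D. \tag{12}$$

**Fluctuations within $\Omega_0$.** Reveal a tableau letter by letter, and within each letter reveal rows $k,k-1,\dots,2$. Row $1$ is then determined. Consider revealing the number $s$ of letters $h$ in row $i$, after a given history. Let $d_s$ and $f_s$ be the weight and mean for each value of $s$.

The possible values form an interval. Three consecutive weights are the entries of $Q_{W_{h,i-1}}$ in the directions $y_h,e_i$ at a suitable point, so Lemma 1 shows that $(d_s)$ is log-concave. Comparing every $f_s$ with the value at a mode gives
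$$\sum_s d_s|f_s-\bar f|\le2n\sum_s\min(d_s,d_{s+1})\,|f_s-f_{s+1}|,$$
where $\bar f$ is the mean given the history.

Take the prefix at $(h,i-1)$ with $s$ letters $h$ in row $i$, and remove one $h$ from its remaining content. Its marks $y_h$ and $e_i$ give exactly the sets for $s$ and $s+1$. By Lemma 4,
$$\min(d_s,d_{s+1})^2(f_s-f_{s+1})^2\le\frac{6k}\eta\Big(d_s+d_{s+1}+2\sum_{j\ge h}\frac{\theta_h}{\theta_j}F_j\Big)\sum_{S\in\mathcal S}\mathcal D_S .$$
For fixed $(h,i)$, the sets $\mathcal S$ are disjoint as the history and $s$ vary. The $F_j$ are weights of disjoint sets of content $c-y_j+y_h$, so the terms $(\theta_h/\theta_j)F_j$ sum to at most $g_{jh}Z\le16Z$. Applying Cauchy–Schwarz, and then summing over the at most $km$ revealing steps, gives
$$\sum_{T\in\Omega_0}\mathrm{wt}(T)\,|f(T)-f_0|\le2kmn\sqrt{204\,km\,Z\,\mathcal D/\eta}. \tag{13}$$

**Convergence.** Put $\bar g=g-\pi(g)$. It is bounded by $M$ in absolute value and is constant on each $\Omega_{ij}$. Since $\langle\bar g,f\rangle_\pi=\langle\bar g,f-f_0\rangle_\pi$, inequalities (11)–(13) give
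$$\langle\bar g,f\rangle_\pi^2\le M^2\,\Gamma\,\mathcal E(f),\qquad\Gamma=O(N^{14}/\eta).$$
Take $f=\mathsf P^{2\tau}\bar g$. The chain is lazy and reversible, so the left side is $\|\mathsf P^\tau\bar g\|_2^4$ and $\mathcal E(f)\le\|\mathsf P^\tau\bar g\|_2^2/(2\tau)$. Hence $\|\mathsf P^\tau\bar g\|_1\le M\sqrt{\Gamma/\tau}$. ∎

## D Proof of Theorem 3

### D.1 The path

Take $\varepsilon$ rational, and put $q=1+\varepsilon/(40N^3)$ and $\eta=1-1/q$. We use the $\eta$-fields $\omega_h(i,j)=q^{-j-\varphi_h(i,j)}$, where $\varphi_h$ is integer valued and nondecreasing to the right and downwards. The endpoints are
$$\varphi^{\rm start}_h=R\chi^0_h,\qquad\varphi^{\rm end}_h=\lceil\log_q\rho_h\rceil+R\chi_h ,$$
where $\chi_h^0$ is defined like $\chi_h$, with $A^h$ and $B^h$ both equal to the $h$th shape of $T_0$.

Let $w_-$ and $w_+$ be the least and greatest cell weights. Choose the least integer $R$ with
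$$q^R\ge(40/\varepsilon)\,(km)^n\,2^{N(N+1)}\,(w_+/w_-)^{2mN}.$$
It is polynomially bounded. There are at most $(km)^n$ relaxed tableaux with $n$ cells, and $2^{-N(N+1)}\le\psi\le1$ on their shapes. This gives the following.

- At the start, all tableaux other than $T_0$ have total weight at most $(\varepsilon/20)\,\mathrm{wt}(T_0)$. In particular, unit scales are $16$-balanced.
- At the end, there is a computable constant $C$ such that each admissible tableau has weight $C\prod_zw(z,T(z))$, up to a factor in $[e^{-\varepsilon/20},1]$. The other tableaux have total weight at most $(\varepsilon/20)\,Cw_-^n$.

At stage $r$ use $\varphi=\max\{\varphi^{\rm start}-r,\ \min\{\varphi^{\rm end},\varphi^{\rm start}+r\}\}$, which is again nondecreasing. The end is reached after a polynomial number $J$ of stages. Each stage changes every weight by a factor between $q^{-mN}$ and $q^{mN}$, and $q^{mN}<\sqrt2$.

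### D.2 Sampling

Suppose the scales up to stage $r$ are $16$-balanced, so that $\pi(\Omega_0)\ge1/(16m^2)$. The weighted distribution on $\Omega_0$ from the previous stage has density at most $32m^2$ with respect to the current $\pi$. At stage zero the same holds for the point mass at $T_0$. By Theorem 2, a block of $\tau$ steps gives a sample from $\pi$ with error at most $32m^2\sqrt{\Gamma/\tau}$.

To obtain a sample in $\Omega_0$, continue until a block ends there. Theorem 2 applies to each further block, because the restriction of $\pi$ to the complement of $\Omega_0$ has a density of the required kind. After $O(m^2\log(1/\xi))$ blocks, the chance of no return is at most $\xi$ plus the accumulated error. Errors add over blocks and stages. Any inverse polynomial total error can therefore be achieved in polynomial time, and repeating the whole procedure gives independent samples.

### D.3 The scales

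For $i\ne j$, let $Q$ be the form of $\Psi_0$ at $(\mu,c-y_i-y_j)$. The vector
$$\frac{y_i}{Q(y_i,y_j)}+\frac{y_l}{Q(y_l,y_j)}-\frac{2y_j}{Q(y_j,y_j)}$$
is orthogonal to $y_j$. By (4), $Q(y_j,y_j)\,Q(y_i,y_l)\le2\,Q(y_i,y_j)\,Q(y_l,y_j)$, which reads
$$g_{ij}\,g_{jl}\le2g_{il}. \tag{14}$$

Suppose the estimates of Section 3.4 are accurate. Then $g_{ij}\le G_{ij}\le4\max(g_{ij},1/16)$. Consider a directed cycle of length $\ell$, and call an edge small if $g_{ij}<1/16$. If there are no small edges, (14) and $g_{ii}=1$ bound the product of the $g_{ij}$ by $2^\ell$. Otherwise, each stretch of $s$ edges between consecutive small edges has product at most $16\cdot2^s$, and the factor $16$ is cancelled by the $1/16$ of the next small edge.

In both cases the product of the $G_{ij}$ is at most $8^\ell$. So the lengths $3-\log_2G_{ij}$ have no negative cycle, and shortest path distances solve (2), with $|p_i|=O(m)$. The new scales are $8$-balanced at the current stage, and hence $16$-balanced at the next.

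### D.4 The estimate

The ratio between successive values of $Z(c)$ is the mean, under the weighted distribution on $\Omega_0$, of a computable function with values in $[1/\sqrt2,\sqrt2]$. By Hoeffding's inequality, polynomially many samples estimate all $J$ ratios to relative error $\varepsilon/(20J)$, and all the $g_{ij}$ to additive error $1/32$, with probability at least $3/4$. We abandon the run if (2) is infeasible or a block limit is reached. All numbers have polynomial bit length.

Multiply the ratios by the initial $\mathrm{wt}(T_0)$ and divide by $C$. If $K(c)>0$ then $K(c)\ge w_-^n$, and the result lies within a factor $1\pm\varepsilon/2$ of $K(c)$. If $K(c)=0$, the result is below $w_-^n/2$. We output zero whenever it is below this threshold. Taking the median of $O(\log(2/\delta))$ runs gives the stated confidence.

When $K(c)>0$, the weighted distribution on $\Omega_0$ at the last stage is within $\varepsilon/4$ of the target in total variation. Calibrating with failure probability $\varepsilon/4$ and sampling with error $\varepsilon/4$ proves the last assertion. ∎
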